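\documentclass[10pt, a4paper, reqno]{amsart}

\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand\ab{\mathbf{a}}
\newcommand\bb{\mathbf{b}}
\newcommand\eb{\mathbf{e}}
\newcommand\sv{\mathbf{s}}
\newcommand\tb{\mathbf{t}}
\newcommand\ub{\mathbf{u}}
\newcommand\vb{\mathbf{v}}
\newcommand\yb{\mathbf{y}}
\newcommand\ddd{\,\mathrm{d}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}
\newcommand\KK{\mathbb{K}}
\newcommand\Os{\mathcal{O}}
\newcommand\Bs{\mathcal{B}}
\newcommand\Cs{\mathcal{C}}
\newcommand\pfr{\mathfrak{p}}
\newcommand\Xfr{\mathfrak{X}}
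\newcommand\Ufr{\mathfrak{U}}
\newcommand\eps{\varepsilon}
\newcommand\Oabs{O_{\mathrm{abs}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Integral points on smooth cubic surfaces]
{Integral points of bounded height\\ on smooth cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\setcounter{tocdepth}{1}

\begin{abstract}
  We count integral points of bounded anticanonical height on smooth cubic surfaces over $\QQ$ with three coplanar rational lines, one of which serves as the boundary. We obtain an upper bound of the expected order for all these surfaces, and an asymptotic formula for the split ones and for the Fermat cubic. The results extend to del Pezzo surfaces of degrees two and one.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

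The conjectures of Manin \cite{FMT89} and Peyre \cite{Pey95} describe how the rational points of a Fano variety are distributed by height. Smooth cubic surfaces over $\QQ$ are a well-known open case. If the surface contains three coplanar rational lines, then Heath-Brown \cite{HB97} showed that there are $O(B^{4/3+\eps})$ points of height at most $B$ outside the lines, while the conjectured order is $B$ times a power of $\log B$. For the Fermat cubic, this improved work of Hooley \cite{Hoo80} on numbers that are sums of two cubes in two ways. Lower bounds of the conjectured order are available in many cases \cite{SSD98,FLS18}.

This article is about the corresponding problem for integral points, for which a general framework is due to Chambert-Loir and Tschinkel \cite{CLT10}. Asymptotic formulas are known, among other cases, for partial compactifications of vector groups \cite{CLT12}, for toric varieties \cite{San23}, for some singular quartic del Pezzo surfaces \cite{DW24,BDOW26}, and for the split smooth quintic del Pezzo surface with a line as the boundary \cite{BD25}. We treat smooth cubic surfaces with a line as the boundary. To our knowledge, no asymptotic formula was known for any such pair.

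Surfaces of lower degree cause no extra work. Let $X$ be a smooth del Pezzo surface of degree $d\le 3$ over $\QQ$. By a \emph{line} we mean a $(-1)$-curve over $\overline\QQ$. Let $D\subset X$ be a union of $4-d$ disjoint lines, each defined over $\QQ$, and let $\pi:X\to Y$ be their contraction. Then $Y$ is a smooth quartic del Pezzo surface, and the finite set $Z=\pi(D)$ avoids its lines. \emph{We assume throughout that $Y$ contains a smooth conic defined over $\QQ$.} For $d=3$, this says that $D$ is one of three coplanar rational lines. Put
\begin{equation*}
  U=X\setminus D,\qquad \rho=\rk\Pic U=\rk\Pic Y.
\end{equation*}
Let $\Xfr$ be any flat projective model of $X$ over $\ZZ$, and let $\Ufr\subset\Xfr$ be the complement of the closure of $D$. We single out two cases.
\begin{itemize}
  \item[(S)] All lines on $X$ are defined over $\QQ$. Here $\rho=6$.
  \item[(F)] $X$ is the Fermat cubic $x_0^3+x_1^3+x_2^3+x_3^3=0$, and $D$ is the line given by $x_0+x_1=x_2+x_3=0$. Here $\rho=3$.
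\end{itemize}

\subsection{Heights}

The class $-K_X-D$ is not big, so we order the points by an anticanonical height. Fix any adelic metric on $\omega_X^{-1}$. It defines a height $H$ on $X(\QQ)$ and a Tamagawa measure $\tau_v$ on $X(\QQ_v)$ for every place $v$, as in \cite{Pey95}. For a cubic surface, one may take the usual height of $\PP^3$. Let $V\subset X$ be the complement of all lines, and let
\begin{equation*}
  N(B)=|\{x\in\Ufr(\ZZ)\cap V(\QQ):H(x)\le B\}|.
\end{equation*}

\subsection{The main result}

Let $\chi$ be the nontrivial character modulo $3$. Define
\begin{align*}
  \alpha&=\tfrac1{180},&\gamma_\infty&=1,&\gamma_p&=(1-\tfrac1p)^2&&\text{in case (S)},\\
  \alpha&=\tfrac12,&\gamma_\infty&=L(1,\chi)=\tfrac{\pi}{3\sqrt3},&\gamma_p&=(1-\tfrac1p)(1-\tfrac{\chi(p)}p)&&\text{in case (F)}.
\end{align*}

\begin{theorem*}
  For every pair $(X,D)$ as above, $N(B)\ll B(\log B)^{\rho-1}$. In the cases {\rm(S)} and {\rm(F)},
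  \begin{equation*}
    N(B)=(c+o(1))B(\log B)^{\rho-1}\qquad(B\to\infty),
  \end{equation*}
  where
  \begin{equation*}
    c=\alpha\,\gamma_\infty^3\,\tau_\infty(X(\RR))\prod_p\gamma_p^3\,\tau_p(\Ufr(\ZZ_p)).
  \end{equation*}
  The product converges, and $c>0$ if $\Ufr(\ZZ_p)\ne\emptyset$ for all $p$.
\end{theorem*}

For the Fermat cubic, this has the following explicit form.

\begin{cor*}
  The number of integer solutions of $x_0^3+x_1^3+x_2^3+x_3^3=0$ with
  \begin{equation*}
    \max_i|x_i|\le B,\qquad \gcd(x_0+x_1,x_2+x_3)=1,\qquad (x_0+x_2)(x_0+x_3)\ne0
  \end{equation*}
  is asymptotic to
  \begin{equation*}
    \frac{20\pi^3\sigma_\infty}{3^8\sqrt3}
    \prod_{p\equiv1\,(3)}\Bigl(1-\frac1p\Bigr)^6\Bigl(1+\frac6p\Bigr)
    \prod_{p\equiv2\,(3)}\Bigl(1-\frac1{p^2}\Bigr)^3\cdot B(\log B)^2,
  \end{equation*}
  where $\sigma_\infty=\lim_{\eps\to0}(2\eps)^{-1}\vol\{x\in[-1,1]^4:|x_0^3+\dots+x_3^3|\le\eps\}$.
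\end{cor*}

In Section~\ref{sec:expected}, we compare the Theorem with the general predictions and deduce the Corollary.

\begin{remark*}
  Since $U\cong Y\setminus Z$, the Theorem is also a counting result for the complement of a subset of codimension two; compare \cite{CH20}. However, it would not follow formally from Manin's conjecture for $Y$, even with equidistribution and a geometric sieve. Near $D(\RR)$, the condition $H\le B$ bounds the height on $Y$ only by $O(B^2)$. Outside the cases (S) and (F), we prove only the upper bound.
\end{remark*}

\subsection{Overview of the proof}

The main difficulty is to show that few points lie close to $D(\RR)$. In Section~\ref{sec:boundary}, we count such points on the fibers of the two complementary conic bundles of $Y$. The use of this pair of fibrations goes back to Salberger (see \cite{Bro07}) and was developed in \cite{BB11,BS19}. As in \cite{HB97}, the points on a conic fall into classes indexed by divisors of the discriminant, and the points in one class are well spaced.

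On a short arc, this allows one point per class. The resulting total has exactly the order of the main term, however short the arcs are. We observe that classes differing only at primes $p\le z$ can be merged, at a cost in the spacing that depends only on $z$. This saves a power of $\log z$, which is enough. Gaining logarithms from small prime factors is reminiscent of Hooley's work on roots of congruences \cite{Hoo64}.

Away from $D(\RR)$, we regard $X$ as a blow-up of a quadric, as Slater and Swinnerton-Dyer \cite{SSD98} did for their lower bound. We use four such descriptions in case (S) and two in case (F). A symmetry condition assigns to each point a description in which the relevant lattices are expected to have at least one point in the relevant box (Section~\ref{sec:restrictions}). This device was introduced for quintic del Pezzo surfaces by de la Bret\`eche \cite{Bre02} and applied to integral points in \cite{BD25}. In Section~\ref{sec:main}, we show that almost none of these lattices is too skew, count their points, and impose integrality by a form of Ekedahl's sieve \cite{Eke91}.

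The only counting result for $Y$ that we quote is the upper bound in \cite[Theorem~1.1]{BS19}: if a smooth quartic del Pezzo surface $Y$ over $\QQ$ of Picard rank $\rho$ has a rational point and contains a conic defined over $\QQ$, and $H_Y$ is an anticanonical height, then
\begin{equation}\label{eq:BS}
  |\{y\in Y(\QQ)\text{ not on a line}:H_Y(y)\le T\}|\ll T(\log(T+2))^{\rho-1}.
\end{equation}

\subsection{Notation and conventions}

We write $\|\cdot\|$ for the maximum norm, $v_p$ for the $p$-adic valuation (extended to $\overline\QQ_p$), and $t_+=\max\{t,0\}$. We take $B\ge3$. Unless stated otherwise, implied constants may depend on $\Xfr$, $D$, $H$ and the coordinates fixed in Section~\ref{sec:parameterization}. The constant in $\Oabs$ is absolute.

\section{Passage to conic bundles and quadrics}\label{sec:parameterization}

Fix an anticanonical height $H_Y$ on $Y$, and the distance on $Y(\RR)$ induced by an embedding in $\PP^4(\RR)$. Put $\delta(x)=\dist(\pi(x),Z)$. The norm of the canonical section of $\Os(D)$ is $\asymp\delta$ at the real place. On $\Ufr(\ZZ)$, the product of its norms at the finite places is $\asymp1$. Since $-K_X=\pi^*(-K_Y)-D$, this gives
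\begin{equation}\label{eq:H_HY}
  H(x)\asymp\delta(x)H_Y(\pi(x))\qquad(x\in\Ufr(\ZZ)).
\end{equation}

\subsection{Conic bundles}\label{sec:conic}

For a conic class $F$ on $Y$, we write $F'=-K_Y-F$. This is again a conic class, and $F\cdot F'=2$. Take $F$ defined over $\QQ$. As $Y(\QQ)\ne\emptyset$, the two pencils give a finite double cover $Y\to\PP^1\times\PP^1$, so $Y$ has an equation
\begin{equation*}
  w^2=\Phi(\sv;\tb)
\end{equation*}
with an integral form $\Phi$ of bidegree $(2,2)$. A rational point is represented by primitive $\sv,\tb\in\ZZ^2$ and $w\in\ZZ$, and $H_Y\asymp\|\sv\|\|\tb\|$.

Let $\Delta(\sv)$ be the discriminant of the binary quadratic form $\Phi(\sv;\cdot)$. Since there are four singular geometric fibers, $\Delta$ is a separable quartic form. In particular, the coefficients of $\Phi(\sv;\cdot)$ have no common zero, so their greatest common divisor is bounded for primitive $\sv$. Let $e\ge1$ be the number of closed points of $\{\Delta=0\}$. Let $r$ be the number of those over which both components of the fiber are defined over the residue field. Then $\rho=r+2$.

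For large $p$, let $n_p$ be the number of roots $\sv\in\PP^1(\FF_p)$ of $\Delta$. At such a root, $\Phi(\sv;\cdot)$ has rank one. We call the root \emph{split} if this form is a square over $\FF_p$, and let $n_p^+$ be the number of split roots. We apply the prime ideal theorem to the residue fields of $\{\Delta=0\}$ and to the fields of definition of the components. It gives
\begin{equation}\label{eq:mertens}
  \sum_{p\le y}\frac{n_p}p=e\log\log y+O(1),\qquad
  \sum_{p\le y}\frac{n_p^+}p=\frac{e+r}2\log\log y+O(1).
\end{equation}

\subsection{Quadric models}\label{sec:models}

The rest of this section concerns the cases (S) and (F). Let $\KK=\QQ$ in case (S), and $\KK=\QQ(\zeta)$ with $\zeta=e^{2\pi i/3}$ in case (F). Its ring of integers $\Os$ is a principal ideal domain, and all lines on $X$ are defined over $\KK$.

In case (S), choose conic classes $F$ and $G\ne F,F'$ on $Y$. Then $F\cdot G=1$. Each of the pairs $(F,G)$, $(F',G)$, $(F,G')$, $(F',G')$ defines a birational morphism from $Y$ to $Q=\PP^1\times\PP^1$.

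In case (F), the line $x_0+\zeta x_2=x_1+\zeta x_3=0$ meets $D$ and is disjoint from its conjugate. The images of these two lines in $Y$ have conjugate conic classes $F,G$ with $F\cdot G=1$. Each of the pairs $(F,G)$, $(F',G')$ defines a birational $\QQ$-morphism from $Y$ to the Weil restriction $Q$ of $\PP^1_\KK$. The only rational lines on $X$ are $D$ and two lines meeting it, so $Y$ has no rational line.

We call these $\mu$ pairs the \emph{models}, where $\mu=4$ in case (S) and $\mu=2$ in case (F). We fix coordinates on the bases of the four pencils, compatibly with conjugation. The images of a rational point under $F,G,F',G'$ are represented by primitive vectors $\ub,\vb,\ub',\vb'\in\Os^2$. In case (F), we take $\vb=\overline\ub$ and $\vb'=\overline{\ub'}$.

We describe the model $(F,G)$; everything applies equally to the others. Let
\begin{equation*}
  \Lambda_0=\ZZ^2\times\ZZ^2\ \text{ in case (S)},\qquad
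  \Lambda_0=\{(\ub,\overline\ub):\ub\in\Os^2\}\ \text{ in case (F)}.
\end{equation*}
Each point of $Q(\QQ)$ has four, respectively six, representatives in $\Lambda_0$ with $\ub,\vb$ primitive.

The map $X\to Q$ is the blow-up of $n=8-d$ points $P_1,\dots,P_n\in Q(\KK)$. We number them so that $Y$ is the blow-up of the first four. Let $P_i$ be given by $L_i(\ub)=M_i(\vb)=0$, with primitive linear forms $L_i,M_i$ over $\Os$. As $X$ has no curves of self-intersection below $-1$, the $L_i$ are pairwise nonproportional, and so are the $M_i$. The curves $L_i=0$ and $M_i=0$ give lines on $X$. In case (F), we may assume that conjugation permutes the $P_i$ by $i\mapsto i^*$, where $*$ is $(12)(34)$, and that $M_{i^*}=\overline{L_i}$.

For a rational point different from $P_1,\dots,P_4$, put
\begin{equation*}
  a_i=\gcd(L_i(\ub),M_i(\vb))\quad(1\le i\le4),\qquad \ab=(a_1,\dots,a_4),\qquad a=a_1a_2a_3a_4.
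\end{equation*}
In case (S), we take $a_i>0$. In case (F), we take $a_1,a_3$ modulo units and put $a_2=\overline{a_1}$, $a_4=\overline{a_3}$. By a \emph{tuple} we mean any quadruple of nonzero elements of $\Os$ normalized in this way. Its product, always denoted by the corresponding italic letter, is a positive integer. Let
\begin{equation*}
  R_1=\frac{\|\ub\|^2}a,\qquad R_2=\frac{\|\vb\|^2}a,\qquad
  m(\ab)=\max\Bigl\{1,\frac{|a_1|^2}a,\dots,\frac{|a_4|^2}a\Bigr\},
\end{equation*}
and
\begin{equation*}
  \delta'=\min_{1\le i\le4}\max\Bigl\{\frac{|L_i(\ub)|}{\|\ub\|},\frac{|M_i(\vb)|}{\|\vb\|}\Bigr\}.
\end{equation*}
In case (F), we have $R_1=R_2$ and $m(\ab)=1$. We also have $\delta'\asymp1$ in that case, because $P_1,\dots,P_4$ are not real.

\subsection{Heights and measures}\label{sec:heights}

Let $E_i\subset Y$ be the line over $P_i$ for $i\le4$. The relations $-K_Y=2F+2G-\sum E_i=F+F'=G+G'$ give
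\begin{equation}\label{eq:HY}
  H_Y\asymp\delta'aR_1R_2,\qquad
  \frac{\|\ub'\|}{\|\ub\|}\asymp\delta'R_2,\qquad
  \frac{\|\vb'\|}{\|\vb\|}\asymp\delta'R_1.
\end{equation}

We need an exact formula for $H$ as well. Put $s=u_1/u_2$ and $t=v_1/v_2$. We use affine coordinates $\xi_1,\xi_2$ on $Q$, defined by $(s,t)=(\xi_1,\xi_2)$ in case (S) and by $(s,t)=(\xi_1+\zeta\xi_2,\xi_1+\overline\zeta\xi_2)$ in case (F). The measures
\begin{equation*}
  \ddd\nu_v=\frac{\ddd\xi_1\ddd\xi_2}{\max\{1,|s|_v\}^2\max\{1,|t|_v\}^2}
\end{equation*}
belong to an adelic metric on $\omega_Q^{-1}$ with height $\|\ub\|^2\|\vb\|^2$. On the common open subset $Q^\circ=Q\setminus\{P_1,\dots,P_n\}$ of $Q$ and $X$, the two metrics differ by positive continuous functions $h_v$, so that
\begin{equation}\label{eq:hv}
  H=\|\ub\|^2\|\vb\|^2\prod_vh_v,\qquad \ddd\tau_v=h_v^{-1}\ddd\nu_v.
\end{equation}

Let $S$ be the set of primes $p\le z$. We take $z\ge3$ so large that the following holds for all $p\notin S$. The $L_i$ remain pairwise nonproportional modulo the primes above $p$, and so do the $M_i$. Over $\ZZ_p$, the scheme $\Xfr$ is the blow-up of the standard smooth model of $Q$ in the closure of $\{P_1,\dots,P_n\}$, and it induces the metric at $p$.

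For such $p$, a point lies in $\Ufr(\ZZ_p)$ if and only if, for each $i>4$, no prime above $p$ divides both $L_i(\ub)$ and $M_i(\vb)$. Moreover, $h_p$ is the absolute value of the Jacobian of the blow-up, which is a local equation of the exceptional divisor. Hence $h_p=|a|_p$ at integral points. Let $\bb$ be the tuple of the parts of $a_1,\dots,a_4$ prime to $S$, and let $h_S=h_\infty\prod_{p\in S}h_p$. We obtain
\begin{equation}\label{eq:H_exact}
  H(x)=h_S(x)\,\frac{\|\ub\|^2\|\vb\|^2}{b}\qquad(x\in\Ufr(\ZZ)\cap V(\QQ)).
\end{equation}

\section{Points close to the boundary}\label{sec:boundary}

In this section, $(X,D)$ is any pair as in the introduction. Let $N^\partial(B;\eta)$ be the number of points counted by $N(B)$ that satisfy $\delta(x)\le\eta$. Put $q_z=\prod_{p\le z}p$.

\begin{prop}\label{prop:boundary}
  There is $\eta_0>0$ such that, uniformly for $0<\eta\le\eta_0$ and $z\ge3$,
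  \begin{equation*}
    \limsup_{B\to\infty}\frac{N^\partial(B;\eta)}{B(\log B)^{\rho-1}}\ll\frac1{\sqrt{\log z}}+\eta q_z.
  \end{equation*}
  In particular, the left-hand side tends to $0$ as $\eta\to0$.
\end{prop}

We deduce this from the next two lemmas. Fix $P\in Z$, and choose the coordinates of Section~\ref{sec:conic} so that $P$ lies over $\sv=(1,0)$. Then $\Delta(1,0)\ne0$, since $P$ is not on a line of $Y$. Let $S_1$ be the finite set of primes that are at most $7$, or divide $\Delta(1,0)$, the discriminant of $\Delta$, or the content of $\Phi(\sv;\cdot)$ for some primitive $\sv$. For primitive $\sv$ with $\Delta(\sv)\ne0$, define $g_z(\sv)=\prod_{p^k\|\Delta(\sv)}g_z(p^k;\sv)$, where
\begin{equation*}
  g_z(p^k;\sv)=\begin{cases}
    2k+1,&\text{if $k\ge2$ or $p\in S_1$,}\\
    0,&\text{if $k=1$, $p\notin S_1$, and $\sv$ is not split modulo $p$,}\\
    1,&\text{if $k=1$, $p\notin S_1$, $\sv$ is split modulo $p$, and $p\le z$,}\\
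    2,&\text{if $k=1$, $p\notin S_1$, $\sv$ is split modulo $p$, and $p>z$.}
  \end{cases}
\end{equation*}

\subsection{Points on a short arc of a conic}

\begin{lemma}\label{lem:arc}
  Let $\eta_0$ be sufficiently small, $0<\theta\le\eta_0$ and $\lambda\ge1$. For primitive $\sv$ with $\Delta(\sv)\ne0$, the number of $y\in Y(\QQ)$ over $\sv$ with $\dist(y,P)\le\theta$ and $\|\tb\|\le\lambda\|\sv\|$ is
  \begin{equation*}
    \ll g_z(\sv)(1+\theta\lambda q_z).
  \end{equation*}
\end{lemma}

\begin{proof}
  We may assume that there is such a point. Then $\sigma=s_2/s_1\ll\theta$, and therefore $|\Delta(\sv)|\asymp\|\sv\|^4$. For two distinct points $(\tb,w)$ and $(\tilde\tb,\tilde w)$ of the fiber, put
  \begin{equation*}
    J=\Phi(\sv;\tb+\tilde\tb)-(w+\tilde w)^2.
  \end{equation*}
  This integer is the value of the bilinear form attached to the conic. It is nonzero because a smooth conic contains no line.

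  Let $p^k\|\Delta(\sv)$ with $k\ge1$. After a unimodular change of $\tb$, which may depend on $p$ and $\sv$, we have $\Phi(\sv;\tb)=At_1^2+A't_1t_2+A''t_2^2$ with $v_p(A)\le v_p(A'),v_p(A'')$. Then $v_p(4A)$ is bounded, and it is zero for $p\notin S_1$. Fix $\sqrt A\in\overline\QQ_p$, and let
  \begin{equation*}
    \ell_\pm=2At_1+A't_2\pm2w\sqrt A,\qquad\text{so that}\quad\ell_+\ell_-=\Delta(\sv)t_2^2.
  \end{equation*}
  The \emph{type} of the point at $p$ is $j=\min\{k,v_p(\ell_+)\}\in\frac12\ZZ\cap[0,k]$. We have $v_p(\ell_+)\ge j$ and $v_p(\ell_-)\ge k-j$. From
  \begin{equation*}
    4AJ=\ell_+\tilde\ell_-+\ell_-\tilde\ell_+-2\Delta(\sv)t_2\tilde t_2,
  \end{equation*}
  we see that $p^k\mid4AJ$ if the two points have the same type.

  There are at most $2k+1$ types. Suppose that $k=1$ and $p\notin S_1$. If $\sv$ is split modulo $p$, then $\sqrt A\in\ZZ_p$, and there are at most two types. If it is not, then $A$ is a nonresidue, so $p$ divides $2At_1+A't_2$ and $w$. Then $p^2\mid\Delta(\sv)t_2^2$, and $p$ divides $\tb$. Hence the fiber has no rational point in that case.

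  We sort the points by their types at all $p\mid\Delta(\sv)$, except that we ignore the primes $p\le z$ with $p\notin S_1$ and $p\|\Delta(\sv)$. This gives at most $g_z(\sv)$ classes. Two distinct points of the same class satisfy
  \begin{equation}\label{eq:J_lower}
    |J|\gg|\Delta(\sv)|/q_z\gg\|\sv\|^4/q_z.
  \end{equation}

  The fibration is a submersion at $P$, so we can complete $\sigma$ to smooth local coordinates $(\sigma,\xi)$ on $Y(\RR)$ centered at $P$. Our points have $\xi\ll\theta$. The vector $\yb=(t_1,t_2,w/s_1)$ has norm $\asymp\|\tb\|$. It is a zero of the quadratic form $q_\sigma=\Phi(1,\sigma;y_1,y_2)-y_3^2$, whose coefficients are bounded. Write $\yb=\pm\|\yb\|\yb_0$, with the sign chosen so that $\yb_0$ is a Lipschitz function of $(\sigma,\xi)$. Since $\yb_0$ and $\tilde\yb_0$ are zeros of $q_\sigma$,
  \begin{equation*}
    |J|=s_1^2\|\yb\|\|\tilde\yb\|\,|q_\sigma(\yb_0-\tilde\yb_0)|\ll\|\sv\|^4\lambda^2|\xi-\tilde\xi|^2.
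  \end{equation*}
  By \eqref{eq:J_lower}, the values of $\xi$ in one class are $\gg(\lambda q_z)^{-1}$ apart. Hence each class has $O(1+\theta\lambda q_z)$ elements.
\end{proof}

\subsection{Summation over a thin sector}

The next estimate follows the method of Shiu \cite{Shi80} and Nair \cite{Nai92}. We include the proof because we need uniformity in $z$ and in arbitrarily thin sectors.

\begin{lemma}\label{lem:sector}
  For $z\ge3$, $T\ge T_0(z)$ and $1\le T'\le T$, we have
  \begin{equation*}
    \sum_{|s_1|\le T,\ 0<|s_2|\le T'}g_z(\sv)\ll\frac{TT'(\log T)^r}{\sqrt{\log z}},
  \end{equation*}
  where $\sv$ is primitive with $\Delta(\sv)\ne0$. The implied constant is independent of $z$.
\end{lemma}

\begin{proof}
  Fix $s_2$, and put $y=T^{1/2}$. We may assume that $y\ge z$ and $|\Delta(\sv)|\le y^9$. The condition $p^k\mid\Delta(\sv)$ confines $s_1$ to $O(1)$ classes modulo $p^k$. Indeed, $\Delta(\sv)=\Delta(1,0)\prod_i(s_1-\vartheta_is_2)$ with distinct $\vartheta_i$, and for primitive $\sv$ all but one of these factors have bounded valuation. For $p\notin S_1$, there are $n_p$ classes if $p\nmid s_2$, and none otherwise.

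  Write $|\Delta(\sv)|=p_1^{k_1}\cdots p_l^{k_l}$ with $p_1<\dots<p_l$. Let $m=p_1^{k_1}\cdots p_j^{k_j}$ be the longest initial product that is at most $y$. Put $p_*=p_{j+1}$, or $p_*=\infty$ if $j=l$.

  We first dispose of two cases. If $p_*\le y^{1/2}$ and $m\le y^{1/2}$, then $\Delta(\sv)$ has a divisor $p^k\in(y^{1/2},y]$ with $k\ge2$. If $p_*\le\exp(96)$ and $m>y^{1/2}$, then it has a divisor in $(y^{1/2},y]$ composed of bounded primes. Each case occurs for $O(Ty^{-1/4})$ values of $s_1$. By the divisor bound, $g_z(\sv)\ll T^{1/16}$, so their contribution is $O(T^{15/16})$.

  In the remaining cases, one of the following holds:
  \begin{itemize}
    \item $p_*>y^{1/2}$; then we put $i=1$;
    \item $m>y^{1/2}$ and $y^{1/(i+1)}<p_*\le y^{1/i}$ for some $i\ge2$ with $y^{1/i}>\exp(96)$.
  \end{itemize}
  Then $\Delta(\sv)/m$ has at most $9(i+1)$ prime factors, counted with multiplicity, so it contributes at most $3^{9(i+1)}$ to $g_z(\sv)$. The contribution of $m$ depends only on $m$ and on $s_1$ modulo $m$. Furthermore, $\Delta(\sv)$ has no prime factor $p\le y^{1/(i+1)}$ with $p\nmid m$. By the upper bound sieve \cite[Theorem~2.2]{HR74} and \eqref{eq:mertens}, the number of such $s_1$ in a given class modulo $m$ is
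  \begin{equation*}
    \ll\frac Tm\prod_{\substack{p\le y^{1/(i+1)}\\p\nmid ms_2,\ p\notin S_1}}\Bigl(1-\frac{n_p}p\Bigr)
    \ll\frac Tm\Bigl(\frac m{\varphi(m)}\cdot\frac{|s_2|}{\varphi(|s_2|)}\Bigr)^4\frac{i^4}{(\log T)^e}.
  \end{equation*}

  Let $f(m)$ be $(m/\varphi(m))^4$ times the sum of $\prod_{p^k\|m}g_z(p^k;\sv)$ over the possible classes of $s_1$ modulo $m$. Then $f$ is multiplicative, with $f(p^k)\ll k$. We have $f(p)\le n_p^++O(1/p)$ for $p\le z$, and $f(p)\le2n_p^++O(1/p)$ for $p>z$. By \eqref{eq:mertens},
  \begin{equation*}
    \sum_{m\le y}\frac{f(m)}m\ll\exp\Bigl(\sum_{p\le y}\frac{f(p)}p\Bigr)\ll\Pi:=\frac{(\log T)^{e+r}}{\sqrt{\log z}}.
  \end{equation*}
  This handles $i=1$. For $i\ge2$, we use Rankin's trick with $\sigma=24i/\log y\le1/4$. For $p\le y^{1/i}$, we have $p^\sigma=1+O(\sigma\log p)$, and $\sum_{p\le y^{1/i}}\sigma(\log p)/p\ll1$. Hence the sum of $f(m)/m$ over the relevant $m$ is at most
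  \begin{equation*}
    y^{-\sigma/2}\prod_{p\le y^{1/i}}\sum_{k\ge0}\frac{f(p^k)}{p^{k(1-\sigma)}}\ll\exp(-12i)\,\Pi.
  \end{equation*}
  The series $\sum_ii^43^{9i}\exp(-12i)$ converges. So the sum over $s_1$ is
  \begin{equation*}
    \ll\Bigl(\frac{|s_2|}{\varphi(|s_2|)}\Bigr)^4\frac{T(\log T)^r}{\sqrt{\log z}},
  \end{equation*}
  and the first factor has bounded mean over $0<|s_2|\le T'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:boundary}]
  It suffices to count the points with $\delta(x)=\dist(\pi(x),P)$. Both conic bundles have $r=\rho-2$, so we may also assume that $\|\sv\|\le\|\tb\|$. We divide the points into the ranges
  \begin{equation*}
    \theta/2<\delta(x)\le\theta,\qquad\lambda/2<\|\tb\|/\|\sv\|\le\lambda,
  \end{equation*}
  where $\theta\in\{\eta,\eta/2,\eta/4,\dots\}$ and $\lambda\in\{1,2,4,\dots\}$. By \eqref{eq:H_HY}, we have $\|\sv\|\le T$ for some $T\asymp(B/\theta\lambda)^{1/2}$.

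  The fiber through $P$ becomes a line on $X$, so $s_2\ne0$ for $x\in V$. Hence $1\le|s_2|\ll\theta T$, which gives $\lambda/\theta\ll B$. Thus $T\ll B$, and each of $\theta,\lambda$ takes $O(\log B)$ values.

  If $T<T_0(z)$, then $\theta\asymp_z1$ and $\lambda\asymp_zB$. By Lemma~\ref{lem:arc}, these ranges contribute $O_z(B)$, which is negligible because $\rho\ge2$. By Lemmas~\ref{lem:arc} and \ref{lem:sector}, the other ranges contribute
  \begin{equation*}
    \ll\sum_{\theta,\lambda}(1+\theta\lambda q_z)\frac{B(\log B)^r}{\lambda\sqrt{\log z}}
    \ll\Bigl(\frac1{\sqrt{\log z}}+\eta q_z\Bigr)B(\log B)^{r+1}.\qedhere
  \end{equation*}
\end{proof}

The points with $\delta(x)>\eta_0$ have $H_Y\ll B$ by \eqref{eq:H_HY}. Together with \eqref{eq:BS}, Proposition~\ref{prop:boundary} therefore proves the upper bound in the Theorem.

\section{Further restrictions}\label{sec:restrictions}

From now on, we are in case (S) or (F).

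\subsection{Symmetry}

For the model $(F,G)$, let $M(B)$ be the number of points counted by $N(B)$ that satisfy
\begin{equation}\label{eq:symmetry}
  \|\ub\|\le\|\ub'\|,\qquad\|\vb\|\le\|\vb'\|.
\end{equation}
Let $M^\circ(B)$ be the number of those for which both inequalities are strict. Every point satisfies the weak inequalities in at least one model, and the strict ones in at most one. Hence
\begin{equation}\label{eq:sandwich}
  \sum_{\text{models}}M^\circ(B)\le N(B)\le\sum_{\text{models}}M(B).
\end{equation}
By \eqref{eq:HY}, condition \eqref{eq:symmetry} implies $R_1,R_2\gg1/\delta'$. In this range, the following bound has the expected order.

\begin{lemma}\label{lem:upper}
  Let $\ab$ be a tuple, $0<\theta\ll1$ and $R,R'\gg1/\theta$, with $R=R'$ in case {\rm(F)}. There are $O(\theta^2RR')$ rational points with this $\ab$ and with $\delta'\le\theta$, $R_1\le R$, $R_2\le R'$.
\end{lemma}

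\begin{proof}
  If there is such a point, then $\gcd(a_i,a_j)$ divides the resultant of $L_i$ and $L_j$. For two such points, each $a_i$ divides $\det(\ub,\tilde\ub)$, so this determinant is $0$ or $\gg a$ in absolute value. Hence distinct values of $(u_1:u_2)$ are $\gg1/R$ apart. They all lie within $O(\theta)$ of the zeros of $L_1L_2L_3L_4$. In case (S), there are thus $O(\theta R)$ values in $\PP^1(\RR)$, and similarly $O(\theta R')$ values of $(v_1:v_2)$. In case (F), there are $O(\theta^2R^2)$ values in $\PP^1(\CC)$, and they determine the points.
\end{proof}

\subsection{Restriction to a compact set and to large boxes}

With $S$ as in Section~\ref{sec:heights}, put
\begin{equation*}
  W_S=X(\RR)\times\prod_{p\in S}\Ufr(\ZZ_p).
\end{equation*}
Let $W_S^\circ$ be the open subset where all components lie in $Q^\circ$. We write $\tau$ and $\nu$ for the product measures. The complement of $W_S^\circ$ in $W_S$ has $\tau$-measure zero.

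\begin{prop}\label{prop:restrict}
  Fix $S$ and $\kappa>0$. There are a compact set $\Cs\subset W_S^\circ$ and $\eps_0>0$ with the following property. For $0<\eps\le\eps_0$ and large $B$, all but at most $\kappa B(\log B)^{\rho-1}$ of the points counted by $M(B)$ lie in $\Cs$ and satisfy
  \begin{equation}\label{eq:interior}
    \min\{R_1,R_2\}>B^\eps m(\ab).
  \end{equation}
\end{prop}

\begin{proof}
  By Proposition~\ref{prop:boundary}, we may assume that $\delta(x)\ge\eta$ for some $\eta=\eta(\kappa)$. Then $H_Y\ll B$, where implied constants may now depend on $\eta$.

  Divide $\delta'$, $R_1$, $R_2$ into dyadic ranges of sizes $\theta$, $R$, $R'$. By \eqref{eq:HY} and \eqref{eq:symmetry}, we have $R,R'\gg1/\theta$ and $\theta aRR'\ll B$. In particular, $a,R,R'\ll B$. In case (S), we sum the bound of Lemma~\ref{lem:upper} over one of $R,R'$, and obtain $O(\theta B/a)$ for each of the $O(\log B)$ values of the other. In case (F), the sum over $R=R'$ is $O(\theta B/a)$. The sum of $1/a$ over all tuples with $a\ll B$ is $O((\log B)^4)$ in case (S) and $O((\log B)^2)$ in case (F). So each $\theta$ contributes $O(\theta B(\log B)^{\rho-1})$, and we may assume that $\delta'\ge\eta'$ for a suitable $\eta'>0$.

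  If we restrict the sum of $1/a$ to the tuples with $a/b>A$, the bound is multiplied by the sum of $1/a$ over the tuples supported on $S$ with $a>A$. This tends to $0$ as $A\to\infty$, so we may assume that $a/b\le A$. The integral points with $\delta\ge\eta$, $\delta'\ge\eta'$ and $a/b\le A$ stay away from all $P_i$ at the places in $S\cup\{\infty\}$. Hence they lie in a compact set $\Cs\subset W_S^\circ$.

  It remains to impose \eqref{eq:interior}. Implied constants may now depend on $\eta'$ as well. On $V$, the numbers $L_i(\ub)$ and $M_i(\vb)$ are nonzero multiples of $a_i$. Together with $R_1,R_2\gg1$, this gives $R_1,R_2\gg m(\ab)$. If \eqref{eq:interior} fails in case (S), then one of $R,R'$ takes only $O(1+\eps\log B)$ values, and there are $O((1+\eps\log B)B(\log B)^4)$ points. In case (F), the number of points for which it fails is
  \begin{equation*}
    \ll\sum_{\ab:\ a\ll B}\min\{B^{2\eps},B/a\}\ll(1+\eps\log B)B\log B.
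  \end{equation*}
  Both bounds are acceptable for small $\eps$.
\end{proof}

\section{Evaluation of the main term}\label{sec:main}

By a \emph{cell} we mean a relatively compact product $\Omega=\prod_{v\in S\cup\{\infty\}}\Omega_v\subset W_S^\circ$ of positive measure, where each $\Omega_p$ is compact and open and $\Omega_\infty$ is semialgebraic. In case (S), we also require each $\Omega_v$ to be a product of two subsets of $\PP^1(\QQ_v)$.

Fix a cell $\Omega$, a number $h>0$, and $0<\eps<1/4$. Let $M_\Omega(B;h)$ be the number of $x\in\Ufr(\ZZ)\cap V(\QQ)$ that lie in $\Omega$ and satisfy
\begin{equation}\label{eq:region}
  h\|\ub\|^2\|\vb\|^2\le bB,\qquad\min\{\|\ub\|^2,\|\vb\|^2\}>bR_0,\qquad\text{where }R_0=B^\eps m(\bb).
\end{equation}

\begin{prop}\label{prop:cell}
  Let $\gamma_S=\gamma_\infty\prod_{p\in S}\gamma_p$. As $B\to\infty$,
  \begin{equation*}
    M_\Omega(B;h)=\frac{\alpha\gamma_S^3\nu(\Omega)}{\mu h}\Bigl(1+\Oabs\Bigl(\eps+\frac1z\Bigr)+o(1)\Bigr)B(\log B)^{\rho-1}.
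  \end{equation*}
\end{prop}

The proof occupies the next three subsections. There, $B$ is large, and implied constants other than those in $\Oabs$ may depend on $S,\Omega,h,\eps$. On $\Omega$, we have $a/b\ll1$.

We call a tuple $\bb$ \emph{admissible} if $b\le B$ and its entries are prime to $S$ and pairwise coprime. Only admissible tuples occur in $M_\Omega(B;h)$. For these, the lattice
\begin{equation*}
  \Lambda(\bb)=\{(\ub,\vb)\in\Lambda_0:b_i\mid L_i(\ub),\ b_i\mid M_i(\vb)\text{ for }1\le i\le4\}
\end{equation*}
has index $b^2$ in $\Lambda_0$. In case (F), the conditions on $\vb$ are the conjugates of those on $\ub$.

\subsection{Skew lattices}

An admissible $\bb$ is \emph{skew} if there is $(\ub,\vb)\in\Lambda(\bb)$ such that $\|\ub\|^2$ or $\|\vb\|^2$ is positive and less than $B^{-\eps/2}b/m(\bb)$.

\begin{lemma}\label{lem:skew}
  We have $\sum_{\bb\text{ skew}}1/b\ll B^{-\eps/5}$.
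\end{lemma}

\begin{proof}
  We may assume that $\ub$ is the short vector.

  Consider case (S). If $L_i(\ub)=0$ for some $i\le4$, then the other three congruences show that $b/b_i$ divides $\ub$. This gives $\|\ub\|^2\ge b/m(\bb)$, which is false. Hence each $b_i$ divides the nonzero integer $L_i(\ub)$. For $b\le C\le2B$, there are $O(CB^{-\eps/2})$ possible $\ub$, and each gives $O(B^{\eps/4})$ tuples. Dyadic summation proves the claim.

  In case (F), write $\ub=g\ub_0$ with $g\in\Os$ and $\ub_0$ primitive. Since $P_1,\dots,P_4$ are not rational, $\ub_0$ defines a point $y\in Y(\QQ)$, with its own tuple $\ab$. Let $\mathbf c$ be the tuple with $c_i=\gcd(a_i,b_i)$. As $b_i$ divides $gL_i(\ub_0)$ and $\overline gM_i(\overline{\ub_0})$, the quotient $b_i/c_i$ divides $\gcd(b_i,g)\gcd(b_i,\overline g)$. The $b_i$ are pairwise coprime, so $b/c\le|g|^2$. Therefore $\|\ub_0\|^2\le B^{-\eps/2}c$, and \eqref{eq:HY} gives
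  \begin{equation*}
    H_Y(y)\ll\|\ub_0\|^4/a\le\|\ub_0\|^4/c\le B^{-\eps}c.
  \end{equation*}
  No line on $Y$ is rational, so the lines contain only finitely many rational points. For $C/2<c\le C\le2B$, there are thus $O(CB^{-\eps}(\log B)^2)$ possible $y$ by \eqref{eq:BS}. Each gives $O(B^{\eps/4})$ tuples $\mathbf c$ by the divisor bound. For given $\mathbf c$, the sum of $1/b$ is $O((\log B)^2/C)$. Dyadic summation proves the claim again.
\end{proof}

By Lemma~\ref{lem:upper}, any one tuple contributes $O(B(\log B)/b)$ to $M_\Omega(B;h)$. Hence the skew tuples contribute $O(B)$ in total.

\subsection{Lattice points and the sieve}

Let $\bb$ be admissible and not skew, and put $b_i=1$ for $i>4$. An element $(\ub,\vb)\in\Lambda(\bb)$ is a \emph{candidate} if $\ub,\vb$ are primitive at the primes above $S$ and the corresponding point lies in $\Omega$. Consider the pairs
\begin{equation}\label{eq:pairs}
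  (u_1,u_2),\qquad(v_1,v_2),\qquad\bigl(L_i(\ub)/b_i,\,M_i(\vb)/b_i\bigr)\quad(1\le i\le n)
\end{equation}
of additive maps $\Lambda(\bb)\to\Os$. A candidate is \emph{improper} if its point is not in $V$, or if some prime $\pfr$ of $\Os$ above a prime $p\notin S$ divides both entries of one of these pairs.

We count candidates with weight $1/4$ in case (S) and $1/6$ in case (F). By Section~\ref{sec:heights}, the contribution of $\bb$ to $M_\Omega(B;h)$ is then the number of proper candidates satisfying \eqref{eq:region}. Put
\begin{equation*}
  \omega=\gamma_S\nu(\Omega)/\mu,\qquad\beta=B^{-\eps/4},\qquad\sigma(\bb)=\frac1z+\sum_{p\mid b}\frac1p.
\end{equation*}

\begin{lemma}\label{lem:box}
  Let $R_0\le R,R'\le B^2$, with $R=R'$ in case {\rm(F)}. The box
  \begin{equation*}
    \Bs=\{(\ub,\vb)\in\Lambda_0\otimes\RR:\|\ub\|^2\le bR,\ \|\vb\|^2\le bR'\}
  \end{equation*}
  contains $\omega RR'(1+O(\beta))$ candidates. The number of improper ones is
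  \begin{equation*}
    \Oabs(\sigma(\bb)\omega RR')+O(\beta^{1/2}RR'\log B).
  \end{equation*}
\end{lemma}

\begin{proof}
  Consider the lattice of all $\ub\in\Os^2$ with $b_i\mid L_i(\ub)$ for $i\le4$. By Minkowski's second theorem, the product of its smallest and largest successive minima is $\asymp b$. (In case (F), the minima come in equal pairs.) As $\bb$ is not skew, the largest is $\ll\beta(bR_0)^{1/2}$. The same holds for $\vb$. Hence $\Lambda(\bb)$ has a reduced basis $\eb_1,\dots,\eb_4$ contained in $O(\beta)\Bs$. The coordinates of the lattice points in $\Bs$ with respect to this basis satisfy $|k_j|\le N_j$, for some $N_j\gg1/\beta$ with $N_1N_2N_3N_4\ll RR'$.

  We normalize Haar measures by $\Lambda_0$ and substitute $u_1=su_2$, $v_1=tv_2$. The primitive elements of $\Lambda_0\otimes\ZZ_p$ over $\Omega_p$ then have measure $\gamma_p\nu_p(\Omega_p)$. The real points over $\Omega_\infty$ with $\|\ub\|,\|\vb\|\le1$ have volume $\nu_\infty(\Omega_\infty)$ in case (S), and $(\pi/\sqrt3)\nu_\infty(\Omega_\infty)$ in case (F). After multiplication by the weight, the product of these numbers is $\omega$.

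  Let $\Gamma$ be a lattice with $q\Lambda(\bb)\subset\Gamma\subset\Lambda(\bb)$, where $q\le\beta^{-1/2}$ is prime to $S$. Its index in $\Lambda_0$ is prime to $S$. After rescaling $\ub$ and $\vb$, counting its candidates in $\Bs$ amounts to counting the points of a bounded number of lattice cosets in a fixed bounded semialgebraic set, where the lattice has a basis of length $O(q\beta)$. By the Lipschitz principle, their number is
  \begin{equation}\label{eq:sublattice}
    \frac{\omega RR'}{[\Lambda(\bb):\Gamma]}(1+O(q\beta)).
  \end{equation}
  The case $q=1$ is the first assertion.

  The candidates outside $V$ lie on a fixed hypersurface, so there are $O(\beta RR')$ of them. Now let $(\phi,\psi)$ be one of the pairs \eqref{eq:pairs}. The maps $\phi,\psi$ are linearly independent over $\KK$. For $\pfr$ above $p\notin S$, let $\Gamma_\pfr\supset p\Lambda(\bb)$ be the sublattice on which both are divisible by $\pfr$. If $p\nmid b$, its index is at least $p^2$.

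  If $p\mid b$, its index is still at least $p$. To see this, note that locally at $\pfr$, the vector $\ub$ is subject to at most one congruence $b_j\mid L_j(\ub)$. So $L_j/b_j$ takes unit values, and there is a primitive solution of $L_j(\ub)=0$, at which all other $L_i$ are units. The same applies to $\vb$.

  By \eqref{eq:sublattice}, the primes $z<p\le\beta^{-1/2}$ account for $\Oabs(\sigma(\bb)\omega RR')$ improper candidates. For $p>\beta^{-1/2}$, number the basis so that $\phi(\eb_1)\ne0$, and put
  \begin{equation*}
    \vartheta=\phi(\eb_1)\psi-\psi(\eb_1)\phi.
  \end{equation*}
  This is a nonzero linear form in $k_2,k_3,k_4$. Its values on $\Bs$, and also $\phi(\eb_1)$, are bounded by a fixed power of $B$. It vanishes at $O(\beta RR')$ lattice points of $\Bs$.

  Fix $k_2,k_3,k_4$ with $\vartheta\ne0$. A point of $\Gamma_\pfr$ has $\pfr\mid\vartheta$, which leaves $O(\log B)$ primes $\pfr$. If $\pfr\nmid\phi(\eb_1)$, then $k_1$ is determined modulo $p$, and so it has $O(\beta^{1/2}N_1)$ values. Finally, there are $O(\log B)$ primes $\pfr\mid\phi(\eb_1)$. For each of them, $\Gamma_\pfr$ satisfies a nontrivial linear congruence modulo $p$, so it has $O(\beta^{1/2}RR')$ points in $\Bs$. Altogether, the primes $p>\beta^{-1/2}$ contribute $O(\beta^{1/2}RR'\log B)$.
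\end{proof}

\subsection{Summation over the tuples}

\begin{proof}[Proof of Proposition~\ref{prop:cell}]
  Let $\bb$ be admissible and not skew, and put $T=B/(bh)$. The region \eqref{eq:region} is empty unless $T>R_0^2$.

  In case (F), the region is a difference of two boxes. By Lemma~\ref{lem:box}, the contribution of $\bb$ is
  \begin{equation}\label{eq:contribution_F}
    \omega(T-R_0^2)_++\Oabs(\sigma(\bb)\omega T)+O(\beta^{1/2}T\log B).
  \end{equation}

  In case (S), the set of candidates is a product. By the proof of Lemma~\ref{lem:box}, its two factors have $\omega_jR(1+O(\beta))$ elements of squared norm at most $bR$, for $R\ge R_0$, where $\omega_1\omega_2=\omega$. By partial summation, the region contains $\omega T(\log(T/R_0^2))_++O(T)$ candidates. It is covered by $\Oabs(\log B)$ boxes with $RR'=2T$ and $R,R'\ge R_0$. So the contribution of $\bb$ is
  \begin{equation}\label{eq:contribution_S}
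    \omega T\Bigl(\log\frac T{R_0^2}\Bigr)_++\Oabs(\sigma(\bb)\omega T\log B)+O(T).
  \end{equation}

  A tuple amounts to $l$ nonzero ideals of $\Os$ whose norms have product $b$, with $l=4$ in case (S) and $l=2$ in case (F). Write these norms as $B^{t_1},\dots,B^{t_l}$. The number of ideals prime to $S$ of norm at most $y$ is asymptotic to $\gamma_S^{2/l}y$. Hence, for a compactly supported Riemann integrable function $f$,
  \begin{equation}\label{eq:harmonic}
    \sum_{\bb\text{ prime to }S}\frac{f(t_1,\dots,t_l)}b=\Bigl(\gamma_S^2\int_{\RR_{\ge0}^l}f\ddd t+o(1)\Bigr)(\log B)^l.
  \end{equation}

  Restricting the sum of $1/b$ over these tuples with $b\le B$ to $p\mid b$ saves a factor $\Oabs(1/p)$. Restricting it to the tuples in which a prime above $p$ divides two entries saves a factor $\Oabs(1/p^2)$. So the terms involving $\sigma(\bb)$ have total $\Oabs(z^{-1}\omega\gamma_S^2h^{-1}B(\log B)^{\rho-1})$, and we may drop the coprimality of the entries at the same cost. By Lemma~\ref{lem:skew}, we may also add the skew tuples to the main terms. The last terms of \eqref{eq:contribution_F} and \eqref{eq:contribution_S} contribute $o(B(\log B)^{\rho-1})$.

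  By \eqref{eq:harmonic}, the main terms sum to
  \begin{equation*}
    \frac{\omega\gamma_S^2}h\bigl((1-2\eps)^{\rho-1}I+o(1)\bigr)B(\log B)^{\rho-1}.
  \end{equation*}
  In case (F), $I$ is the area of the triangle $t_1,t_2\ge0$, $t_1+t_2\le1$, so $I=\frac12=\alpha$. In case (S), with $\Sigma=t_1+\dots+t_4$,
  \begin{equation*}
    I=\int_{\RR_{\ge0}^4}\bigl(1-\Sigma-2(2\max_it_i-\Sigma)_+\bigr)_+\ddd t.
  \end{equation*}
  The integral of $(1-\Sigma)_+$ is $\frac1{120}$. The two integrands differ only on the four cones $2t_i>\Sigma$. On the first, we substitute $t_1=t_0+t_2+t_3+t_4$. Then $(1-\Sigma)_+$ becomes $(1-t_0-2t_2-2t_3-2t_4)_+$, and the integrand of $I$ becomes $(1-3t_0-2t_2-2t_3-2t_4)_+$. Therefore,
  \begin{equation*}
    I=\frac1{120}\Bigl(1-\frac48+\frac4{24}\Bigr)=\frac1{180}=\alpha.\qedhere
  \end{equation*}
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the Theorem]
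  The upper bound was proved in Section~\ref{sec:boundary}. For the asymptotic formula, fix $S$ and $\kappa>0$. Take $\Cs$ and $\eps\le\kappa$ from Proposition~\ref{prop:restrict}, and enlarge $\Cs$ so that $\tau(W_S\setminus\Cs)\le\kappa$. Cover $\Cs$ by finitely many disjoint cells $\Omega$ on each of which $h_S$ varies by a factor of at most $1+\kappa$. Let $h_\Omega^-$ and $h_\Omega^+$ be the infimum and supremum of $h_S$ on $\Omega$.

  Since $am(\ab)\ge bm(\bb)$, condition \eqref{eq:interior} implies the second condition in \eqref{eq:region}. Conversely, a point of $\Omega$ satisfying \eqref{eq:region} has $\delta'\gg1$ and $R_1,R_2\gg B^\eps$. By \eqref{eq:HY}, it satisfies \eqref{eq:symmetry} strictly when $B$ is large. In view of \eqref{eq:H_exact}, we obtain
  \begin{equation*}
    \sum_\Omega M_\Omega(B;h_\Omega^+)\le M^\circ(B)\le M(B)\le\sum_\Omega M_\Omega(B;h_\Omega^-)+\kappa B(\log B)^{\rho-1}.
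  \end{equation*}
  By \eqref{eq:hv}, both sums $\sum_\Omega\nu(\Omega)/h_\Omega^\pm$ tend to $\tau(W_S)$ as $\kappa\to0$.

  We apply Proposition~\ref{prop:cell}, let $B\to\infty$ and then $\kappa\to0$, and sum over the $\mu$ models using \eqref{eq:sandwich}. It follows that the upper and lower limits of $N(B)/(B(\log B)^{\rho-1})$ are both
  \begin{equation*}
    \alpha\gamma_S^3\tau(W_S)(1+\Oabs(1/z)).
  \end{equation*}

  For large $p$, we have
  \begin{equation}\label{eq:good_p}
    \tau_p(\Ufr(\ZZ_p))=\frac{|\Ufr(\FF_p)|}{p^2}=1+\frac{t_p}p+\frac{d-3}{p^2},
  \end{equation}
  where $t_p$ is the trace of Frobenius on $\Pic Y_{\overline\QQ}$. This is $6$ in case (S) and $3+3\chi(p)$ in case (F). Hence $\gamma_p^3\tau_p(\Ufr(\ZZ_p))=1+O(p^{-2})$, and letting $z\to\infty$ gives the asymptotic formula. Each $\Ufr(\ZZ_p)$ is open in $X(\QQ_p)$, so it has positive measure if it is nonempty.
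\end{proof}

\section{Interpretation of the asymptotic formula}\label{sec:expected}

For a height attached to an ample class $L$, the predictions of \cite{BM90,BT98} are governed by the first effective class of the form $K_X+tL$. For integral points, one replaces $K_X$ by $K_X+D$, as in \cite{CLT10}. Here $L=-K_X$, and $D$ is effective but not big, so the critical value is $t=1$. This is the exponent of $B$. The adjoint class is that of the rigid divisor $D$, whose contraction is $Y$. This accounts for the exponent $\rk\Pic Y-1$ of $\log B$.

Accordingly, one expects the constant of Peyre \cite{Pey95} for $Y$, with the volume of the adelic points replaced by the $\tau$-volume of $X(\RR)\times\prod_p\Ufr(\ZZ_p)$. In the cases (S) and (F), the basis $F,G,E_1,\dots,E_4$ of $\Pic Y_{\overline\QQ}$ is permuted by the Galois group. Hence the cohomological factor is $1$, and the Artin $L$-function is $\zeta(s)^6$, respectively $\zeta(s)^3L(s,\chi)^3$. Its leading coefficient at $s=1$ is $\gamma_\infty^3$, and the convergence factors are $\gamma_p^3$. It remains to compare $\alpha$ with Peyre's cone constant $\alpha(Y)$.

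\begin{lemma}
  We have $\alpha(Y)=\alpha$.
\end{lemma}

\begin{proof}
  In case (S), the value $\alpha(Y)=1/180$ is computed in \cite{Der07}. In case (F), let $(t_0,t_1,t_2)$ be the coordinates dual to the basis $F+G$, $E_1+E_2$, $E_3+E_4$ of $\Pic Y$. The effective cone is generated by the sums of pairs of conjugate lines. Its dual is therefore given by
  \begin{equation*}
    0\le t_1,t_2\le t_0,\qquad t_1+2t_2\le2t_0,\qquad 2t_1+t_2\le2t_0.
  \end{equation*}
  On the anticanonical hyperplane $2t_0-t_1-t_2=1$, this is the square $0\le t_1,t_2\le1$, with the measure $\frac12\ddd t_1\ddd t_2$. Hence $\alpha(Y)=\frac12$.
\end{proof}

\begin{proof}[Proof of the Corollary]
  We apply case (F) to the Fermat cubic $\Xfr\subset\PP^3_\ZZ$ with the usual height. The points of $\Ufr(\ZZ)$ are the pairs $\pm x$ of solutions with $\gcd(x_0+x_1,x_2+x_3)=1$. The condition $(x_0+x_2)(x_0+x_3)\ne0$ removes the other two rational lines, and the remaining lines contain only finitely many rational points. So the number of solutions is $2N(B)+O(1)$.

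  The measures $\tau_v$ are given by the Leray form \cite[\S5]{Pey95}. Thus $\tau_\infty(X(\RR))=\sigma_\infty/2$, and $\tau_p(\Ufr(\ZZ_p))$ is $(1-1/p)^{-1}$ times the $p$-adic density of the solutions satisfying the coprimality condition. For $p\ne3$, the reduction is smooth and \eqref{eq:good_p} applies. It gives $1+6/p$ for $p\equiv1\pmod3$, and $1$ for $p\equiv2\pmod3$.

  For $p=3$, represent the classes modulo $3$ by $x\in\{0,\pm1\}^4$. A class can contain solutions only if $\sum x_i^3\equiv0\pmod9$, that is, if $\sum x_i=0$. Ten of these classes have $3\nmid x_0+x_1$. By Hensel's lemma, each of the ten has density $1/9$. Hence $\tau_3(\Ufr(\ZZ_3))=\frac32\cdot\frac{10}9=\frac53$. The factors of $2c$ other than those at $p\ne3$ therefore have the product
  \begin{equation*}
    2\cdot\frac12\cdot\Bigl(\frac\pi{3\sqrt3}\Bigr)^3\cdot\frac{\sigma_\infty}2\cdot\Bigl(\frac23\Bigr)^3\cdot\frac53=\frac{20\pi^3\sigma_\infty}{3^8\sqrt3}.\qedhere
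  \end{equation*}
\end{proof}

\end{document}
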